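\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{Theorem}{Theorem}[section]
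\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Second Moments of Triple Product Central $L$-Values]
{Second Moments and Nonvanishing of Central Values of
Triple Product \texorpdfstring{$L$}{L}-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be a newform whose level $N$ is a product of an odd number of
distinct primes, and let $f,g$ range over the newforms of level $N$, the
three weights being fixed and balanced. We extend Guan's exact average of
$L(\frac12,f\times g\times h)$ to unequal weights and Hecke twists, and we
bound the second moment with a power saving by means of an amplified
relative trace formula on $\Sp_4$. It follows that the central value is
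nonzero for $\gg N^{7/6-\epsilon}$ pairs $(f,g)$ for every $h$, and for
$\gg N^{5/4-\epsilon}$ pairs for all but $O(N^\epsilon)$ forms $h$. The
previous lower bound was $N^{3/4-\epsilon}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper studies the central values of triple product $L$-functions as
two of the three newforms vary. Their first moment was computed exactly by
Feigon and Whitehouse \cite{FW} and by Guan \cite{Guan}. Our purpose is to
estimate the second moment, and to deduce that many more of these values
are nonzero than was known.

Throughout, $N$ is square-free and its number $\omega(N)$ of prime factors
is odd. We fix positive integers $k_1,k_2,k_3$, each smaller than the sum
of the other two, and put $\mathbf d=\prod_\nu(2k_\nu-1)$. Let $\cF_\nu$ be
the set of normalized newforms
$f=\sum\lambda_f(n)n^{k_\nu-1/2}e^{2\pi inz}$ of weight $2k_\nu$ on
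$\Gamma_0(N)$. Unless stated otherwise, $L$-functions have no Archimedean
factor and have center $\frac12$. For $h\in\cF_3$ we write $\sum^*$ for a
sum over the pairs $(f,g)\in\cF_1\times\cF_2$ whose local root numbers
\[\varepsilon_p=-p^{3/2}\lambda_f(p)\lambda_g(p)\lambda_h(p)\]
equal $-1$ for all $p\mid N$. Implied constants depend only on the weights
and on $\epsilon>0$, whose value may change from line to line.

Let $D$ be the definite quaternion algebra of discriminant $N$, with
reduced norm $\nr$. In Section \ref{sec.quaternion} we recall the unit
numbers $w_i$ and the lattices $J_{ij}\subset D$ attached to its ideal
classes, the representations $(\rho_\nu,V_\nu)$ of dimension $2k_\nu-1$,
and the vectors $u_i\in V_1\otimes V_2$ given by the Jacquet--Langlands
transfer of $h$. Let $\sigma_N(m)$ be the sum of the divisors of $m$ prime
to $N$, let $\delta(k)$ be $1$ for $k=1$ and $0$ otherwise, and put
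\[A(h)=\sum_{N^{1/4}<p\le 2N^{1/4},\ p\nmid N}|\lambda_h(p)|.\]

\begin{Theorem}[Main Theorem]\label{mainthm}
Let $h\in\cF_3$.
\begin{enumerate}[(i)]
\item For all $m,n\ge1$,
\begin{multline*}
\frac{4\pi^4\,2^{\omega(N)}}{\mathbf d N^2}\sums_{f,g}
\frac{L(\frac12,f\times g\times h)\,\sqrt{mn}\,\lambda_f(m)\lambda_g(n)}
{L(1,\Ad f)L(1,\Ad g)L(1,\Ad h)}\\
=\sum_{i,j}\frac1{w_iw_j}
\sum_{\substack{\alpha,\beta\in J_{ij}\\ \nr\alpha=m,\ \nr\beta=n}}
\big\langle u_i,(\rho_1(\alpha)\otimes\rho_2(\beta))u_j\big\rangle\\
-24\,\frac{\delta(k_1)\sigma_N(m)\sqrt n\,\lambda_h(n)
+\delta(k_2)\sigma_N(n)\sqrt m\,\lambda_h(m)}{(2k_3-1)\varphi(N)}.
\end{multline*}
\item We have
$A(h)^2\sum^*L(\frac12,f\times g\times h)^2\ll N^{13/4+\epsilon}$.
For all but $O(N^\epsilon)$ forms $h$,
\[\sums_{f,g}L(\tfrac12,f\times g\times h)^2\ll N^{11/4+\epsilon}.\]
\item For every $h$ we have
$\sum^*L(\frac12,f\times g\times h)^2\ll N^{23/8+\epsilon}$.
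Moreover there are subsets $\cG_\nu\subset\cF_\nu$ $(\nu=1,2)$,
independent of $h$ and omitting $O(N^{2/3+\epsilon})$ forms, such that
\[\sums_{f\in\cG_1,\ g\in\cG_2}L(\tfrac12,f\times g\times h)^2
\ll N^{17/6+\epsilon}.\]
\end{enumerate}
\end{Theorem}

\begin{remark}
1) For $k_1=k_2=k_3$ and $m=n=1$, the average in (i) is the one in
\cite[Theorem 1.1]{Guan}. There the contributions of the units other than
$\pm1$ are further converted into $L$-values by Waldspurger's formula. The
case of weight $2$ and prime level is in \cite{FW}. Part (i) follows
quickly from known period formulas. The main new results are (ii) and
(iii).

2) If $N$ is prime, the condition on $\varepsilon_N$ can be dropped, since
the other pairs have global root number $-1$.

3) The first moment has size $N^{2+o(1)}$, and the convexity bound for one
value is $N^{5/4+\epsilon}$. Together they bound the second moment by
$N^{13/4+\epsilon}$. Bessel's inequality and the method of \cite{KNS} give
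$N^{3+\epsilon}$; see \eqref{rows}. That bound would still allow each $f$
to have only one partner $g$ with nonzero central value.
\end{remark}

The application to nonvanishing is proved in Section \ref{sec.nonvanishing}.

\begin{Corollary}\label{maincor}
Let $N$ be sufficiently large in terms of the weights. For every
$h\in\cF_3$,
\[\#\{(f,g)\in\cF_1\times\cF_2: L(\tfrac12,f\times g\times h)\ne0\}
\gg N^{7/6-\epsilon}.\]
For all but $O(N^\epsilon)$ forms $h$ this number is
$\gg N^{5/4-\epsilon}$. In particular the central value is nonzero for
$\gg N^{9/4-\epsilon}$ triples $(f,g,h)$.
\end{Corollary}

The best earlier bound that we know of is $N^{3/4-\epsilon}$, obtained in
\cite{FW,Guan} by dividing the first moment by the convexity bound. To
reach the exponent $7/6$ in that way one would need the Weyl-type bound
$N^{5/6+\epsilon}$ for each central value. We do not reach the expected
truth. The Lindel\"of hypothesis predicts a second moment
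$\ll N^{2+\epsilon}$, hence $\gg N^{2-\epsilon}$ nonzero values, and
neither statement is proved here.

\subsection{Period formulas}

Gross and Kudla \cite{GK}, B\"ocherer and Schulze--Pillot \cite{BS96}, and
in general Ichino \cite{Ich} expressed $L(\frac12,f\times g\times h)$ as
the square of a trilinear period on $D^\times$. So the first moment is an
$L^2$-norm on $D^\times\times D^\times$. To treat the second moment as an
$L^2$-norm, we need a period equal to the central value itself.

Such a period is provided by the Yoshida lift \cite{Yos,BS97}. B\"ocherer,
Furusawa and Schulze--Pillot \cite{BFS} computed the restriction of this
lift from $\Sp_4$ to $\SL_2\times\SL_2$ in terms of trilinear periods. For
the lift $Y$ of the pair $(h,h)$, the coefficient of $f\otimes g$ is
essentially $L(\frac12,f\times g\times h)$. Blomer \cite{Blo} estimated an
average of the coefficients with $f=g$, and Liu and Young \cite{LY}
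studied the norm of the same restriction for Saito--Kurokawa lifts. We
bound the restriction of $Y$ by the amplification method of Iwaniec and
Sarnak \cite{IS}, in the relative form used for example in \cite{Nel}.

\subsection{Outline of the proof and of the paper}

After the preliminaries of Section \ref{sec.prelim}, we prove part (i) and
construct $Y$ in Section \ref{sec.periods}. Let $\Phi$ be the cuspidal
part of the restriction of $Y$ to $H=\SL_2\times\SL_2$. The second moment
is $N^{2+o(1)}\|\Phi\|^2$. We spread $\Phi$ out to a Poincar\'e series
$F_\Phi$ on $\Sp_4$ and apply a sum $T$ of Hecke operators. The quantity
$\|TF_\Phi\|^2$ is a relative trace for $H\backslash\Sp_4/H$.

In Section \ref{sec.spectral} we bound it from below by the contribution
of $Y$. The form $Y$ is not square-integrable, but it is an Eisenstein
series on the unitary axis, so its truncated norm is under control. In
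Section \ref{sec.geometric} we bound the same quantity from above. The
orbits are described by the integral solutions of $\det\xi=ab$, where
$\xi$ lies in an Eichler order of level $N$, and we count them by the
geometry of numbers. Section \ref{sec.applications} compares the two
bounds. Part (ii) uses the Hecke operators of degree about $p^3$. Part
(iii) uses those of degree about $p^4$, which cost more but whose
eigenvalues on $Y$ are never small.

\section{Preliminaries}\label{sec.prelim}

In all estimates we may assume that $N$ is large. We write $\|\cdot\|$ for
the Euclidean norm of a matrix. If a lattice of bounded rank has successive
minima $m_1\le m_2\le\cdots$, then their product is comparable to the
covolume, and the number of nonzero vectors of length at most $r$ is
\begin{equation}\label{minkowski}
\ll\sum_{j\ge1}\frac{r^j}{m_1\cdots m_j}.
\end{equation}

\subsection{Newforms and heights}

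For a newform $f$ of level $N$ and weight $2k$, let $\tilde f$ be its lift
to $\Gamma_0(N)\backslash\SL_2(\R)$, so that $|\tilde f|=y^k|f|$. Haar
measures on real groups are fixed independently of $N$. We use Deligne's
bound and the estimates
\[L(1,\Ad f)=N^{o(1)},\qquad L'(1,\Ad f)\ll N^\epsilon,\qquad
\|\tilde f\|^2=N^{1+o(1)},\]
in which the lower bounds are due to Hoffstein and Lockhart \cite{HL}.

For $\ell\mid N$ let $W_\ell\in\SL_2(\R)$ be an Atkin--Lehner matrix. Then
$f|W_\ell=\mu(\ell)\sqrt\ell\lambda_f(\ell)f$. The $\SL_2(\Z)$-translates
of the standard fundamental domain show that the sets
$W_\ell\{0\le\Re z\le1,\ y\ge1/2\ell\}$ cover the modular curve. Applying
$W_N$, so do the sets
\begin{equation}\label{covering}
W_\ell\{0\le\Re z\le1,\ y\ge\ell/2N\},\qquad\ell\mid N.
\end{equation}
For $x\in\SL_2(\R)$ let $\hgt(x)\ge1/2N$ be the largest imaginary part in
the orbit of $x\cdot i$ under the group generated by $\Gamma_0(N)$ and the
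$W_\ell$. A primitive column vector $v=(v_1,v_2)^t\in\Z^2$ defines a cusp
of width $\ell_v=N/(N,v_2)$, and
\begin{equation}\label{height}
\ell_v\|x^{-1}v\|^2\ge1/\hgt(x).
\end{equation}
We put $\eta=\hgt+\hgt^2$.

Let $R=\left(\begin{smallmatrix}\Z&\Z\\N\Z&\Z\end{smallmatrix}\right)$.
Its elements of rank one are the matrices $\xi=c\,v\cdot(-v_2',v_1')$ with
$v,v'$ primitive and $c$ a nonzero multiple of $(\ell_v,\ell_{v'})$. For
these,
\begin{equation}\label{rankone}
\|x_1^{-1}\xi x_2\|=|c|\,\|x_1^{-1}v\|\,\|x_2^{-1}v'\|
\qquad(x_1,x_2\in\SL_2(\R)).
\end{equation}
Let $\mathsf s(x)$ be the minimum of $\|x^{-1}\xi x\|$ over the nonzero
$\xi\in R$ of trace zero. If $\mathsf s(x)<1$, the minimum is attained at
a nilpotent $\xi$, and \eqref{height} and \eqref{rankone} with $v'=v$ give
$\mathsf s(x)\ge1/\hgt(x)$. Hence, for $Z\ge1$,
\begin{equation}\label{sbound}
\mathsf s^{-1}\le Z^{-1}+\chi_Z+\hgt,\qquad\text{where }
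\chi_Z=\min(1,\mathsf s^{-1})\,\1_{\mathsf s\le Z}.
\end{equation}

\begin{Lemma}\label{lemma.gl2}
With integrals over $\Gamma_0(N)\backslash\SL_2(\R)$ and $1\le Z\le N$,
\[\int|\tilde f|^2\eta\ll N^\epsilon,\qquad
\sup_x\sum_{f\in\cF_\nu}|\tilde f(x)|^2\ll N^{1+\epsilon},\qquad
\int\chi_Z\ll N^\epsilon Z^2.\]
\end{Lemma}

\begin{proof}
Both $|\tilde f|$ and $\hgt$ are invariant under the $W_\ell$. So the first
integral is
\[\ll2^{\omega(N)}\int_{1/2N}^\infty\sum_n\frac{\lambda_f(n)^2}{n}
(ny)^{2k}e^{-4\pi ny}(y+y^2)\frac{dy}{y^2}\ll N^\epsilon.\]
For the second bound we may assume $y\ge1/2N$. Up to a negligible error,
$\tilde f(x)=\sum_{n\le N^{1+\epsilon}}a_n\lambda_f(n)$, with $a_n$
independent of $f$ and $\sum|a_n|^2\ll1$. Now use the large sieve
inequality \cite[Theorem 2]{DI}
\[\sum_f\Big|\sum_{n\le X}a_n\lambda_f(n)\Big|^2
\ll(NX)^\epsilon(N+X)\sum|a_n|^2.\]

For the last bound it suffices to show that $\{\mathsf s\le Z\}$ has volume
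$\ll N^\epsilon Z^3$. Write $x=\sigma x_0$, with
$\sigma\in\Gamma_0(N)\backslash\SL_2(\Z)$ and $x_0\cdot i$ in the standard
fundamental domain, of imaginary part $y$. The part $y>N$ has volume
$\ll N^\epsilon$. If $\mathsf s(x)\le Z$, there is a nonzero integral
matrix $\xi_0$ of trace zero with $\|x_0^{-1}\xi_0x_0\|\le Z$ and
$\sigma\xi_0\sigma^{-1}\in R$. The last condition says that $\xi_0$
preserves the line modulo $N$ that labels $\sigma$. If $c$ is the greatest
common divisor of $N$ and the entries of $\xi_0$, it holds for
$\ll N^\epsilon c$ cosets $\sigma$. For each $c\mid N$ there are
$\ll yZ^3/c$ matrices $\xi_0$, by \eqref{minkowski}. Integrating against
$dy/y^2$ over $y\le N$ gives the claim.
\end{proof}

\subsection{Quaternionic forms}\label{sec.quaternion}

We recall Eichler's theory; see \cite{Voi,BS96}. Fix a maximal order
$\cO\subset D$ and representatives $b_i$ of
$D^\times\backslash\widehat D^\times/\widehat\cO^\times$ with
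$\nr b_i\in\widehat\Z^\times$. Put $J_{ij}=D\cap b_i\widehat\cO b_j^{-1}$
and $w_i=\#J_{ii}^\times$. Then $\fm:=\sum_iw_i^{-1}=\varphi(N)/24$, and
$w_i=2$ for all but $O(2^{\omega(N)})$ indices.

Let $(\rho_\nu,V_\nu)$ be the irreducible real orthogonal representation of
$D_\infty^\times/\R^\times$ of dimension $2k_\nu-1$. On the space of
families $\phi=(\phi_i)$, with $\phi_i\in V_\nu$ fixed by $J_{ii}^\times$,
we use the inner product $\sum_iw_i^{-1}\langle\phi_i,\phi_i'\rangle$. An
orthonormal basis consists of real Hecke eigenvectors $\phi_f$
$(f\in\cF_\nu)$, together with the constant $\fm^{-1/2}$ if $k_\nu=1$. The
spectral decomposition of the Brandt matrices reads
\begin{equation}\label{brandt}
\sum_{\alpha\in J_{ij},\ \nr\alpha=n}\rho_\nu(\alpha)
=\sum_{f\in\cF_\nu}\sqrt n\,\lambda_f(n)\,\phi_{f,i}\phi_{f,j}^t
+\delta(k_\nu)\frac{\sigma_N(n)}{\fm}\qquad(n\ge1).
\end{equation}
The entries of $\nr(\alpha)^{k_\nu-1}\rho_\nu(\alpha)$ are harmonic
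polynomials. We put
\[\varphi_\nu(\alpha)=\nr(\alpha)^{k_\nu-1}\rho_\nu(\alpha)
e^{-2\pi\nr\alpha}.\]

As the weights are balanced, $V_1\otimes V_2\otimes V_3$ has an invariant
unit vector $\mathbf t$, unique up to sign. Let
$\iota:V_3\to V_1\otimes V_2$ be the contraction with $\mathbf t$, and put
$u_i=\iota\phi_{h,i}$. By Schur's lemma,
$\|u_i\|^2=\|\phi_{h,i}\|^2/(2k_3-1)$.

\subsection{The symplectic group and its Hecke operators}\label{sec.sp4}

Give $\Q^4=\Q^2\oplus\Q^2$ the sum of the two determinant forms. If
$\bar\xi$ denotes the adjugate of a $2\times2$ matrix $\xi$, the adjoint
of a block matrix is $(\xi_{ij})^*=(\bar\xi_{ji})$. Put
\[G=\Sp_4(\R)=\{\bg:\bg^*\bg=1\},\qquad\Gamma=G\cap M_2(R),\qquad
e=\begin{pmatrix}1_2&0\\0&0\end{pmatrix}.\]
Thus $\Gamma$ is the Siegel congruence subgroup of level $N$, of index
$\prod_{p\mid N}(p+1)(p^2+1)$ in $\Sp_4(\Z)$. The centralizer of $e$ in $G$
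is $H=\SL_2(\R)^2$, and we put $\Delta=\Gamma\cap H=\Gamma_0(N)^2$. A
similitude with positive multiplier is regarded as an element of $G$ after
division by the square root of the multiplier.

For $p\nmid N$ we use the self-adjoint Hecke operators
\[T_1(p)=\Gamma\diag(1,p,1,p)\Gamma,\qquad
T_2(p)=\Gamma\diag(p^{-1},p,1,1)\Gamma.\]
They act on functions on $\Gamma\backslash G$ by summation over cosets,
with no normalizing factor. We identify a double coset with its
characteristic function. The cosets $\gamma\Gamma\subset T_i(p)$ correspond
to the lattices $\gamma\Z_p^4$, taken up to scaling, which we call the
\emph{$i$-neighbors} of $\Z_p^4$. There are $\asymp p^{i+2}$ of them. The
same terminology applies to any lattice $M$ that is self-dual for a
multiple of the form. The $1$-neighbors of $M$ are the preimages of the
Lagrangian planes in $M/pM$.

\section{Period Formulae}\label{sec.periods}

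\subsection{The exact average}

Define
\[c(f,g)=\Big(\sum_iw_i^{-1}\langle\mathbf t,
\phi_{f,i}\otimes\phi_{g,i}\otimes\phi_{h,i}\rangle\Big)^2\ge0.\]

\begin{Proposition}\label{prop.ichino}
We have $c(f,g)=0$ unless $\varepsilon_p=-1$ for all $p\mid N$, and in that
case
\[c(f,g)=\frac{4\pi^4\,2^{\omega(N)}}{\mathbf dN^2}\,
\frac{L(\frac12,f\times g\times h)}{L(1,\Ad f)L(1,\Ad g)L(1,\Ad h)}.\]
\end{Proposition}

\begin{proof}
Write $\mathcal L$ for the quotient of $L$-values. Let $\Psi$ be the form
on $(D^\times(\A)/\A^\times)^3$ obtained by pairing
$\phi_f\otimes\phi_g\otimes\phi_h$ with $\mathbf t$. For the Tamagawa
measure, of total volume $2$, its diagonal period has square
$(2/\fm)^2c(f,g)$, and $\|\Psi\|^2=(2/\fm)^3/\mathbf d$. Ichino's formula
\cite{Ich} states that the quotient of these two numbers is
$\frac18\zeta(2)^2\mathcal L\prod_vI_v$, where $I_v$ is the integral of the
local matrix coefficient, normalized by $L$-factors when $v$ is finite.
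We take the local measures of \cite[Section 2.2]{Guan}. Since $\mathbf t$
is invariant, $I_\infty$ is the volume $4\pi^2$. By
\cite[Section 3.1]{Guan}, $\zeta_p(2)I_p$ equals $1$ for $p\nmid N$ and
$(1-\varepsilon_p)(p-1)p^{-2}$ for $p\mid N$. When all
$\varepsilon_p=-1$ we obtain
\[\frac{\fm\,\mathbf d}2\,c(f,g)
=\frac{\pi^4}{12}\,\frac{2^{\omega(N)}\varphi(N)}{N^2}\,\mathcal L,\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(i)]
Insert \eqref{brandt} for the sums over $\alpha$ and $\beta$. The pairs of
cusp forms give $\sum c(f,g)\sqrt{mn}\lambda_f(m)\lambda_g(n)$. If $k_1=1$,
then $k_2=k_3$ and $\iota=\pm(2k_3-1)^{-1/2}$. So the constant eigenvector
pairs only with $g=h$, and it contributes
$\sigma_N(m)\sqrt n\lambda_h(n)/((2k_3-1)\fm)$. The case $k_2=1$ is
symmetric. Now apply Proposition \ref{prop.ichino}.
\end{proof}

\subsection{A fourth moment}

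The next lemma is of the type proved by Khayutin, Nelson and Steiner
\cite{KNS}. We include a proof by their method in the form that we need.

\begin{Lemma}\label{lemma.fourth}
For every $i$ and $\nu$ we have
$\sum_{f\in\cF_\nu}\|\phi_{f,i}\|^4\ll N^{-1+\epsilon}$.
\end{Lemma}

\begin{proof}
It suffices to show that $\Theta=\sum_f\|\phi_{f,i}\|^2f$ has Petersson
norm $\ll N^\epsilon$. Let $r(n)$ be the number of elements of norm $n$ in
$J_{ii}$. Taking traces in \eqref{brandt}, we see that the $n$-th
coefficient of $\Theta|W_\ell$ is
$\ll n^{k_\nu-1}(r(\ell n)+\sigma_N(n)/\fm)$. The covering
\eqref{covering} gives
\[\|\Theta\|^2\ll N^\epsilon+\sum_{\ell\mid N}\
\sum_{\ell n\le N^{1+\epsilon}}\frac{r(\ell n)^2}{n}.\]
So it is enough to prove that
\begin{equation}\label{meansquare}
\sum_{\ell n\le X}r(\ell n)^2\ll N^\epsilon X/\ell
\qquad(\ell\le X\le N^{1+\epsilon}).
\end{equation}

The elements with norm divisible by $\ell$ form a two-sided ideal $\fl$, of
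covolume $\asymp N\ell^2$. Its trace zero part $\fl^0$ satisfies
$2\fl\subset\ell\Z\oplus\fl^0\subset\fl$, so it has covolume
$\asymp N\ell$. The residue fields of $J_{ii}$ at the primes $p\mid N$ are
commutative. Hence, for $v,v'\in\fl^0$,
\begin{equation}\label{commutator}
4\nr v\nr v'-\tr(v\bar v')^2=\nr(vv'-v'v)\equiv0\pmod{N\ell}.
\end{equation}
Thus the minima of $\fl^0$ satisfy $m_1\ge\sqrt\ell$,
$m_1m_2\gg\sqrt{N\ell}$ and $m_1m_2m_3\gg N\ell$. By \eqref{minkowski}
there are $\ll N^\epsilon\sqrt{X/\ell}$ vectors $v\in\fl^0$ with
$\nr v\le4X$. Only $O(N^\epsilon)$ of them have any given norm. Indeed, by
\eqref{commutator} the inner products of such vectors take $O(N^\epsilon)$
values, and a point on a sphere in $\R^3$ is determined up to two choices
by its inner products with two independent vectors.

Now let $\alpha,\alpha'\in\fl$ have the same norm, at most $X$. Write
$2\alpha=t+v$ and $2\alpha'=t'+v'$ with $t,t'\in\ell\Z$ and
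$v,v'\in\fl^0$. Then $t^2-t'^2=\nr v'-\nr v$. If this is nonzero, then
$(v,v')$ determines $(t,t')$ up to $O(N^\epsilon)$ choices. If it is zero,
there are $\ll1+\sqrt X/\ell$ choices of $(t,t')$ and
$\ll N^\epsilon\sqrt{X/\ell}$ choices of $(v,v')$. This proves
\eqref{meansquare}.
\end{proof}

We draw two consequences. For $m=n=1$, the sum over $i,j$ in Theorem
\ref{mainthm}(i) equals
$\sum_iw_i^{-1}\sum_{\alpha\in J_{ii}^\times}
\langle u_i,(\rho_1(\alpha)\otimes1)u_i\rangle$.
Separating $\alpha=\pm1$, and using
$\|\phi_{h,i}\|^2\ll N^{-1/2+\epsilon}$ for the other terms, we get
\begin{equation}\label{firstmoment}
\sum_{f,g}c(f,g)=\frac2{2k_3-1}+O(N^{-1/2+\epsilon}).
\end{equation}
Next, Bessel's inequality gives
$\sum_gc(f,g)\le\sum_iw_i^{-1}\|\phi_{h,i}\|^2\|\phi_{f,i}\|^2$. The
weights $w_i^{-1}\|\phi_{h,i}\|^2$ sum to $1$. So the Cauchy--Schwarz
inequality, Lemma \ref{lemma.fourth} and symmetry give
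\begin{equation}\label{rows}
\sum_f\Big(\sum_gc(f,g)\Big)^2+\sum_g\Big(\sum_fc(f,g)\Big)^2
\ll N^{-1+\epsilon}.
\end{equation}

\subsection{The Yoshida lift}

Let $\varpi$ be the Weil representation attached to the quadratic space
$(D,\nr)$. Consider the $\operatorname{End}(V_3)$-valued Schwartz function
$\varphi_{12}(\alpha,\beta)
=\iota^t(\varphi_1(\alpha)\otimes\varphi_2(\beta))\iota$. It satisfies
\begin{equation}\label{equivariance}
\varphi_{12}(a\alpha b,a\beta b)
=\rho_3(a)\varphi_{12}(\alpha,\beta)\rho_3(b)\qquad(\nr a=\nr b=1).
\end{equation}
The lattices $J_{ij}$ have level $N$ and square determinant, so
\[Y(\bg)=\sum_{i,j}\frac1{w_iw_j}\sum_{\alpha,\beta\in J_{ij}}
\big\langle\phi_{h,i},(\varpi(\bg)\varphi_{12})(\alpha,\beta)\,
\phi_{h,j}\big\rangle\]
is a function on $\Gamma\backslash G$. Here the inner product is extended
bilinearly.

\begin{Proposition}\label{prop.yoshida}
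\begin{enumerate}[(1)]
\item The cuspidal part of $Y|_H$ is
$\sum_{f,g}c(f,g)\,\tilde f\otimes\tilde g$.
\item For $p\nmid N$,
\[T_1(p)Y=2p^{3/2}\lambda_h(p)Y,\qquad
T_2(p)Y=\big(p^2(1+\lambda_h(p)^2)-1\big)Y.\]
\item There is $\kappa\in C_c^\infty(G)$, independent of $N$ and $h$ and
supported in any prescribed neighborhood of $1$, such that
$Y(\bg)=\int_GY(\bg\bg')\kappa(\bg')\,d\bg'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
On $H$ the Weil representation acts on $\alpha$ and $\beta$ separately. So
(1) follows from \eqref{brandt}, as in the proof of Theorem
\ref{mainthm}(i); compare \cite{BFS}.

Part (2) gives the usual eigenvalues of a Yoshida lift \cite{Yos,BS97}.
They are computed at $p$ and do not depend on the Archimedean function.
Namely, by Eichler's commutation relation, $T_1(p)$ takes the theta series
of a lattice $J=J_{ij}$ to $p$ times the sum of those of the lattices
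$p^{-1/2}J'$, where $J'/pJ$ runs through the $2(p+1)$ totally isotropic
planes. The two families of planes give the $p$-th Brandt matrix acting on
$i$ and on $j$. Further, the Satake parameter of $Y$ in $\SO_5(\CC)$ is
$1\oplus1\oplus\Ad h$, as one also sees from the proof of Proposition
\ref{prop.norm} below. Its trace is $1+\lambda_h(p)^2$, and $T_2(p)+1$ acts
by $p^2$ times this trace.

The entries of $\varphi_{12}$ are $\mathrm U(2)$-finite. By
\eqref{equivariance} they lie in one $\SO(4)$-isotypic subspace of
$\varpi$, which is a finite sum of irreducible representations of $G$
\cite{KV}. Harish-Chandra's theorem \cite[Theorem 1]{HC} therefore gives
$\kappa$ with $\varpi(\kappa)\varphi_{12}=\varphi_{12}$. This proves (3).
\end{proof}

\section{Spectral Side of the Relative Trace Formula}\label{sec.spectral}

Let $\cG_\nu\subset\cF_\nu$ be arbitrary subsets for $\nu=1,2$, and put
\[\Phi=\sum_{f\in\cG_1,\ g\in\cG_2}c(f,g)\,\tilde f\otimes\tilde g,\qquad
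S=\|\Phi\|^2=\int_{\Delta\backslash H}Y\overline\Phi.\]
By Proposition \ref{prop.ichino},
\begin{equation}\label{Smoment}
S=N^{2+o(1)}\sum_{\cG_1\times\cG_2}c(f,g)^2
=N^{-2+o(1)}\sums_{\cG_1\times\cG_2}L(\tfrac12,f\times g\times h)^2.
\end{equation}
To a function $\Psi$ on $\Delta\backslash H$ we attach the Poincar\'e
series
\[F_\Psi(\bg)=\int_{\Delta\backslash H}\Psi(x)
\sum_{\gamma\in\Gamma}\overline{\kappa(x^{-1}\gamma\bg)}\,dx.\]
Let $P$ be $N^{1/4}$ or $N^{1/6}$, and let $\cP$ be the set of primes in
$(P,2P]$ not dividing $N$. Then $\#\cP\asymp P/\log P$. We prove the
following lower bound.

\begin{Theorem}[Main Theorem, spectral side]\label{thm.spectral}
Let $T=\sum_{p\in\cP}\pm T_i(p)$, with $i\in\{1,2\}$ and any signs, and
write $TY=\lambda Y$. Then
\[\lambda^2S^2\ll N^{1+\epsilon}\big(\|TF_\Phi\|^2+1\big).\]
\end{Theorem}

\subsection{The truncated norm of the lift}

\begin{Proposition}\label{prop.norm}
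Let $\Omega$ be the image of $\Sp_4(\Z)\{\bg:\|\bg\|\le N^3\}$ in
$\Gamma\backslash G$. Then $\int_\Omega|Y|^2\ll N^{1+\epsilon}$.
\end{Proposition}

\begin{proof}
We regard $Y$ as a form on $\Sp_4(\A)$ and give the maximal compact
subgroups volume $1$. Let $Q$ be the Klingen parabolic subgroup with Levi
factor $\SL_2\times\GL_1$, where $\SL_2$ acts on the variable $\alpha$. For
a vector $\psi$ in the representation induced from the restriction to
$\SL_2(\A)$ of the cuspidal representation of $h$, let $E(s,\psi)$ be the
Eisenstein series and $M(s)\psi$ the intertwined vector. The unitary axis
is $\Re s=0$, and both are holomorphic there.

\emph{Step 1: $Y$ is an Eisenstein series.}
The function $\tr(\varphi_{12}(\alpha,\beta)\varphi_3(\alpha')^t)$ on
$D_\infty^3$ is invariant under $\mathrm O(4)$. Form its theta series on
$\Sp_6$ for the lattices $J_{ij}$, and average them with the weights
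$(w_iw_j)^{-1}$. This is the average over the genus of $\cO$. By
\eqref{brandt}, if we restrict it to $\Sp_4\times\SL_2$ and pair with
$\tilde h$, we get a nonzero multiple of $Y$.

The Siegel--Weil formula for anisotropic spaces \cite{KR} says that this
average is a multiple of the value at $s=0$ of the associated Siegel
Eisenstein series on $\Sp_6$, which is holomorphic there. The pullback
formula \cite{Gar,Moe} says that the pairing of that series with $\tilde h$
is $E(s,\psi_s)$, where $\psi_s$ is given by a product of doubling zeta
integrals for $\SL_2$. The unramified places contribute the partial Euler
product of $L(s+1,\Ad h)/\zeta(s+2)\zeta(2s+2)$. The other integrals
converge for $\Re s>-1$, because $h$ is tempered. Hence $\psi_s$ is
holomorphic at $0$, and $Y=E(0,\psi_0)$ after rescaling.

Let $\psi=\psi_0+M(0)\psi_0$ be the constant term of $Y$ along $Q$. The
functional equation gives $2Y=E(0,\psi)$. Truncation at logarithmic height
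$C\log N$, with $C$ a large constant, does not change this function on
$\Omega$. The Maass--Selberg relation \cite[Section 4]{Art}, with $s\to0$
along the unitary axis, now gives
\begin{equation}\label{maassselberg}
\int_\Omega|Y|^2\ll[\Sp_4(\Z):\Gamma]\,
\big(\log N+\|M'(0)\|\big)\|\psi\|^2.
\end{equation}
Here $M(s)$ is restricted to the vectors of level $\Gamma$ in a fixed
finite set of $\mathrm U(2)$-types, and $\|\psi\|^2$ is the integral of
$|\psi(m\mathbf k)|^2$ over $m\in\SL_2(\Q)\backslash\SL_2(\A)$ and
$\mathbf k\in\mathrm U(2)\Sp_4(\widehat\Z)$.

\emph{Step 2: the intertwining operator.}
Let $L^*$ denote $L(\cdot,\Ad h)$ with its Archimedean factor included.
Then
\[M(s)=\frac{L^*(1-s)}{L^*(1+s)}\bigotimes_{v\mid N\infty}R_v(s),\]
and the normalized operators $R_v(s)$ are holomorphic and unitary on
$\Re s=0$ \cite[Theorem 7.9]{Sha}. The scalar factor has derivative
$\ll N^\epsilon$ at $0$, and $R_\infty$ does not depend on $N$.

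At $p\mid N$ we induce from the Steinberg representation, so our vectors
are Iwahori-fixed vectors in an unramified principal series. Factor the
intertwining operator into three operators of rank one and apply
\cite[Theorem 3.4]{Cas}. This shows that $R_p$ is a Laurent polynomial of
bounded degree in $z=p^{-s}$, divided by boundedly many factors $1-p^jz$
with $j\in\Z$. The factors with $j=0$ cancel, by unitarity. On $|z|=1$ each
of the others has bounded logarithmic derivative, and its modulus varies by
a factor at most $3$. Unitarity then bounds the numerator on the circle,
hence bounds its coefficients, and we get $\|dR_p/dz\|\ll1$ there. Thus
$\|R_p'(0)\|\ll\log p$, and $\|M'(0)\|\ll N^\epsilon$.

\emph{Step 3: the constant term.}
Since $\nr$ is anisotropic, $\psi$ is the part of the theta series with
$\beta=0$. For $\mathbf k\in\mathrm U(2)$, the function
$(\varpi(\mathbf k)\varphi_{12})(\alpha,0)$ is a polynomial times the
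Gaussian, with the equivariance \eqref{equivariance}. By Schur's lemma and
the decomposition into spherical harmonics, it equals
$q(\nr\alpha)\varphi_3(\alpha)$ for a polynomial $q$ of bounded degree with
bounded coefficients. It is therefore a bounded combination of the images
of $\varphi_3$ under raising operators. By \eqref{brandt},
$m\mapsto\psi(m\mathbf k)$ is the same combination of derivatives of
$\tilde h$. Its squared norm for the adelic measure is
$\ll\|\tilde h\|^2/N\ll N^\epsilon$.

For $p\mid N$, the group $Q(\Z_p)$ has two orbits on the Lagrangian planes
modulo $p$, of relative sizes $1/(p^2+1)$ and $p^2/(p^2+1)$. They are
represented by $1$ and by the Weyl element that acts as the Fourier
transform in $\beta$. At $\beta=0$ the latter multiplies $\1_{\cO_p^2}$ by
$\pm p^{-1}$, since $\cO_p$ has self-dual volume $p^{-1}$. Therefore
\[\|\psi\|^2\ll N^\epsilon\prod_{p\mid N}\frac2{p^2+1}.\]
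Inserting this and Step 2 into \eqref{maassselberg} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm.spectral}}

Let $\Phi^\flat$ equal $\Phi$ where $\hgt(x_1),\hgt(x_2)\le N$, and $0$
elsewhere. By \eqref{height} its support lies in
$\SL_2(\Z)^2\{x:\|x\|\ll N\}$, so $TF_{\Phi^\flat}$ is supported in
$\Omega$. Self-adjointness, unfolding and Proposition
\ref{prop.yoshida}(3) give
\[\langle Y,TF_{\Phi^\flat}\rangle
=\lambda\int_{\Delta\backslash H}Y\overline{\Phi^\flat}
=\lambda S+O(1),\]
because cusp forms decay exponentially in $\hgt$. The same decay and the
crude bound \eqref{crude} below give $\|TF_{\Phi-\Phi^\flat}\|\ll1$. The
theorem follows from the Cauchy--Schwarz inequality and Proposition
\ref{prop.norm}. \qed

\section{Geometric Side of the Relative Trace Formula}\label{sec.geometric}

We keep the notation of Section \ref{sec.spectral}.

\begin{Theorem}[Main Theorem, geometric side]\label{thm.geometric}
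\begin{enumerate}[(1)]
\item If $P=N^{1/4}$ and $T=\sum_{p\in\cP}\pm T_1(p)$, then
\[\|TF_\Phi\|^2\ll N^\epsilon(P^4S+P^7).\]
\item If $P=N^{1/6}$, $T=\sum_{p\in\cP}T_2(p)$ and $1\le Z\le P$, then
\[\|TF_\Phi\|^2\ll N^\epsilon P^6\Big(\frac SZ+N^{1/2}+B_Z\Big),
\qquad B_Z=\max_{f\in\cG_1\cup\cG_2}\int|\tilde f|^2\chi_Z.\]
\end{enumerate}
\end{Theorem}

\subsection{Orbital decomposition}

Put
$K(\bg)=\int_G\overline{\kappa(\bg^{-1}\bg')}\kappa(\bg')\,d\bg'$. We
choose the support of $\kappa$ so small that
$\|\bg e\bg^{-1}-e\|\le\frac12$ on the support of $K$, which is stable
under inversion. If $\tau$ is a product of Hecke operators, unfolding gives
\[\langle\tau F_\Phi,F_\Phi\rangle
=\iint_{(\Delta\backslash H)^2}\overline{\Phi(x)}\Phi(y)
\sum_\gamma\tau(\gamma)K(x^{-1}\gamma y)\,dx\,dy
=I_H(\tau)+I(\tau;\Phi,\Phi).\]
Here $I_H$ collects the terms with $\gamma\in H$, and $I$ the others. We
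define $I(\tau;\Psi,\Psi')$ in the same way for any two functions, and for
any function $\tau$ that is $\Delta$-bi-invariant, invariant under
inversion, and dominated by a product of Hecke operators.

The coset $\gamma H$ is determined by the self-adjoint idempotent
$e'=\gamma e\gamma^{-1}$. The least $d\ge1$ with $de'\in M_2(R)$ is called
its \emph{denominator}; it is prime to $N$. For any multiple $d$ of the
denominator,
\begin{equation}\label{idempotent}
de'=\begin{pmatrix}a&\xi\\ \bar\xi&b\end{pmatrix},\qquad
a,b\in\Z,\quad\xi\in R,\quad a+b=d,\quad\det\xi=ab.
\end{equation}
For $x=(x_1,x_2)\in H$ put $\|\xi\|_x=\|x_1^{-1}\xi x_2\|$. Let $\cE(x)$ be
the set of such idempotents $e'\ne e$ with
$\|x^{-1}e'x-e\|\le\frac12$. For these we have $|b|,\|\xi\|_x\le d/2$ and
$\xi\ne0$. If $d=1$, then $b=0$ and $\xi$ has rank one. Define
\[\mu_\tau(e')=\sum_{\gamma\Delta:\ \gamma e\gamma^{-1}=e'}|\tau(\gamma)|.\]

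For $\gamma\notin H$ the integral $\int_H|K(x^{-1}\gamma y)|\,dy$ is
$O(1)$, and it vanishes unless $\gamma e\gamma^{-1}\in\cE(x)$. Using
$2|\Psi(x)\Psi'(y)|\le|\Psi(x)|^2+|\Psi'(y)|^2$ and the symmetry
$\gamma\mapsto\gamma^{-1}$, we obtain
\begin{equation}\label{schur}
I(\tau;\Psi,\Psi')\ll\int_{\Delta\backslash H}
\big(|\Psi(x)|^2+|\Psi'(x)|^2\big)\sum_{e'\in\cE(x)}\mu_\tau(e')\,dx.
\end{equation}

\subsection{Counting the orbits}

Let $\cN(x,r)$ be the number of nonzero $\xi\in R$ with $\|\xi\|_x\le r$,
and $\cN_0(x,r)$ the number of those of rank one. Let $\cX(x,r)$ be the
number of triples $(a,b,\xi)\in\Z\times\Z\times R$ with $\xi\ne0$,
$\det\xi=ab$ and $|a|,|b|,\|\xi\|_x\le r$. On $H$ we write
\[\eta(x)=\eta(x_1)+\eta(x_2),\qquad
\varsigma(x)=\mathsf s(x_1)^{-1}+\mathsf s(x_2)^{-1},\qquad
W(x)=1+N^{1/2}\eta(x).\]

\begin{Lemma}\label{lemma.count}
For $0<r\ll N^{1/2}$,
\[\cN(x,r)\ll(r+r^2)W(x),\qquad
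\cN_0(x,r)\ll rN^{1/2+\epsilon}\eta(x).\]
For $1\le r\ll N^{1/2}$,
\[\cX(x,r)\ll N^\epsilon\big(r+r^2\varsigma(x)+r^3N^{-1/2}
+r^2N^{1/2}\eta(x)\big)\ll N^\epsilon r^2W(x).\]
\end{Lemma}

\begin{proof}
For $\xi$ of rank one use \eqref{rankone}. Write $c=(\ell_v,\ell_{v'})c'$,
$U=\ell_v\|x_1^{-1}v\|^2$ and $U'=\ell_{v'}\|x_2^{-1}v'\|^2$. Then
\begin{equation}\label{shortrankone}
\|\xi\|_x\ge|c'|\sqrt{UU'/N},\qquad U,U'\ge1/y,
\end{equation}
where $y=\max(\hgt(x_1),\hgt(x_2))\ge1/2N$. The vectors $v$ with
$\ell_v=\ell$ are primitive in a lattice of covolume $N/\ell$. So a dyadic
range of $U$ contains $\ll1+U/N$ of them. For fixed widths and dyadic
ranges, necessarily with $UU'\le Nr^2$, the number of $\xi$ is therefore
\[\ll r\sqrt{\frac N{UU'}}\Big(1+\frac UN\Big)\Big(1+\frac{U'}N\Big)
\ll rN^{1/2}y+r^2y+\frac{r^2}N\ll rN^{1/2}y.\]
There are $\ll N^\epsilon(1+y)$ choices of widths and ranges. This proves
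the bound for $\cN_0$.

The lattice $x_1^{-1}Rx_2$ has covolume $N$. Let $m_1,\dots,m_4$ be its
minima. A vector with nonzero determinant has length at least $1$, so
\eqref{shortrankone} gives $m_1\gg1/W(x)$. The dual lattice is isometric to
$N^{-1/2}x_1^{-1}RW_Nx_2$, and $\hgt(W_Nx_2)=\hgt(x_2)$. By transference,
$m_4\ll N^{1/2}W(x)$. Finally, the map
\[\xi\wedge\xi'\longmapsto
(\xi\bar\xi'-\xi'\bar\xi,\ \bar\xi\xi'-\bar\xi'\xi)\]
is the isomorphism $\bigwedge^2M_2\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$.
It takes $\bigwedge^2R$ into $R\oplus R$, and it turns
$\xi\mapsto x_1^{-1}\xi x_2$ into conjugation by $x_1$ and by $x_2$. Hence
$m_1m_2\gg1/\varsigma(x)$. Now \eqref{minkowski} gives
\[\cN(x,r)\ll rW(x)+r^2\varsigma(x)+r^3N^{-1/2}W(x)+r^4/N.\]
By \eqref{sbound} we have $\varsigma\ll W$, and the divisor bound gives
$\cX\ll N^\epsilon\cN+r\cN_0$. The remaining assertions follow.
\end{proof}

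Taking $\tau=\1_\Gamma$ in \eqref{schur} and adding the terms
$\gamma\in\Delta$, we get, for any $\Psi$,
\begin{equation}\label{crude}
\|F_\Psi\|^2\ll N^\epsilon\int_{\Delta\backslash H}|\Psi|^2W.
\end{equation}
The argument bounds absolute values, so it also justifies the unfolding
above.

The counts in Lemma \ref{lemma.count} are large near the cusps and where
$\varsigma$ is large. The next lemma limits the mass of $\Phi$ there.

\begin{Lemma}\label{lemma.mass}
Let $\Psi=\sum_{\cG_1\times\cG_2}c'(f,g)\,\tilde f\otimes\tilde g$ with
$c'(f,g)\ll c(f,g)$. Then
\begin{gather*}
\int|\Psi|^2\eta\ll N^\epsilon,\qquad
\int|\Psi|^2W\ll S+N^{1/2+\epsilon},\\
\int|\Psi|^2\varsigma\ll S/Z+N^\epsilon(1+B_Z).
\end{gather*}
\end{Lemma}

\begin{proof}
Let $\chi\ge0$ be a function of $x_1$. By the orthogonality of the
$\tilde g$, the triangle inequality and \eqref{rows},
\[\int|\Psi|^2\chi
=\sum_g\|\tilde g\|^2\int\Big|\sum_fc'(f,g)\tilde f\Big|^2\chi
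\ll N^\epsilon\max_{f\in\cG_1}\int|\tilde f|^2\chi.\]
The same holds in the second variable. Now use $\|\Psi\|^2\ll S$, Lemma
\ref{lemma.gl2} and \eqref{sbound}.
\end{proof}

\subsection{Local calculation}

A coset $\gamma\Delta$ is determined by $e'=\gamma e\gamma^{-1}$ and by the
lattice $\gamma\Z^4$ up to scaling, and this lattice is stable under $e'$.
So $\mu_\tau(e')$ can be bounded by counting $e'$-stable lattices, one
prime at a time. Fix $e'$ and $p\in\cP$. The \emph{level} of a lattice
$M\subset\Q_p^4$ as in Section \ref{sec.sp4} is the least $j\ge0$ with
$p^je'M\subset M$.

\begin{Lemma}\label{lemma.local}
Let $i\in\{1,2\}$. The levels of two $i$-neighbors differ by at most $1$. A
lattice of level $0$ has $O(p^2)$ $i$-neighbors of level $0$. A lattice of
level $j\ge1$ has $O(p^{i-1})$ $i$-neighbors of level $j-1$ and
$O(p^{i+1})$ of level $j$.
\end{Lemma}

\begin{proof}
Let $M$ have level $j$ and put $X=p^je'$. First let $i=1$, and let $M'$ be
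the preimage of a Lagrangian plane $\Lambda\subset M/pM$. Then
$pXM'\subset pM\subset M'$, which by symmetry gives the first assertion. If
$j=0$ and $M'$ has level $0$, then $\Lambda$ is the sum of a line in the
image of $X$ and a line in its kernel. This leaves $(p+1)^2$ choices.

Let $j\ge1$. Modulo $p$, the map $X$ is nonzero with square zero, and
$\langle X\cdot,\cdot\rangle$ is an alternating form. So $X$ has rank $2$
modulo $p$. If $M'$ has level $j-1$, then $XM'\subset pM$, so $\Lambda$ is
the kernel of $X$ and $M'$ is unique. If $M'$ has level $j$, then $\Lambda$
is stable under $X$. So it is the kernel, or it is spanned by $v$ and $Xv$
for each of at least $p^2-p$ vectors $v$. This leaves $O(p^2)$ choices.

Now let $i=2$. Two $2$-neighbors have $p+1$ common $1$-neighbors. So the
number of $2$-neighbors of a given level is at most $1/(p+1)$ times the
number of two-step paths of $1$-neighbors ending at that level. From level
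$j\ge1$ there is at most one such path to level $j-2$, there are $O(p^2)$
to level $j-1$, and there are $O(p^4)$ to level $j$. This proves everything
except the count from level $0$ to level $0$. In that case both lattices
are direct sums along $e'$. They agree in one summand and are at distance
$2$ in the tree of the other, which leaves $2(p^2+p)$ choices.
\end{proof}

For distinct $p,p'\in\cP$, the lemma gives the following bounds, up to a
constant, for $\mu_\tau(e')$ in terms of the denominator of $e'$. For all
other denominators $\mu_\tau(e')=0$.
\begin{equation}\label{table}
\begin{array}{c|ccc}
\text{denominator}&p^2&p&1\\ \hline
\tau=T_i(p)^2&P^{2i-2}&P^{2i}&P^{i+3}
\end{array}
\qquad
\begin{array}{c|ccc}
\text{denominator}&pp'&p\text{ or }p'&1\\ \hline
\tau=T_i(p)T_i(p')&P^{2i-2}&P^{i+1}&P^4
\end{array}
\end{equation}

\subsection{The trivial orbit}

The restriction of $\tau$ to $H$ is a Hecke operator $\tau_H$ for $\Delta$,
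and $I_H(\tau)\ll\|\tau_H\Phi\|\|\Phi\|$. It is a combination of the double
cosets of pairs $(\diag(n_1,1),\diag(n_2,1))$, where $n_1n_2$ is a square
because the two blocks of a similitude have the same determinant. For the
$\tau$ in \eqref{table}, such a double coset has degree $\asymp n_1n_2$,
and by Deligne's bound its eigenvalue on $\tilde f\otimes\tilde g$ is
$O(\sqrt{n_1n_2})$. The total degree of $\tau_H$ is $\mu_\tau(e)$.

For $\tau=T_i(p)^2$ the identity has coefficient $O(P^{i+2})$, and all
other terms have $n_1n_2\ge p^2$. So $I_H(\tau)\ll P^{i+2}S$. For
$\tau=T_i(p)T_i(p')$ all terms have $n_1n_2\ge(pp')^2$, and so
$I_H(\tau)\ll P^2S$. Altogether,
\begin{equation}\label{trivialorbit}
\sum_{p,p'\in\cP}|I_H(T_i(p)T_i(p'))|\ll P^{i+3}S.
\end{equation}

\subsection{The nontrivial orbits}

Below, $C$ is a large absolute constant.

\begin{proof}[Proof of Theorem \ref{thm.geometric}(2)]
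A triple $(a,b,\xi)$ in \eqref{idempotent} determines both $d$ and $e'$.
By \eqref{table}, Lemma \ref{lemma.count} and $P^3=N^{1/2}$,
\begin{align*}
\sum_{p,p'\in\cP}\ \sum_{e'\in\cE(x)}\mu_{T_2(p)T_2(p')}(e')
&\ll P^2\cX(x,CP^2)+P^4\cX(x,CP)+P^6\cN_0(x,1)\\
&\ll N^\epsilon\big(P^5+P^6\varsigma(x)+P^6N^{1/2}\eta(x)\big).
\end{align*}
Insert this in \eqref{schur}, apply Lemma \ref{lemma.mass}, and add
\eqref{trivialorbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.geometric}(1)]
For the terms $p=p'$ we argue in the same way:
\begin{align*}
\sum_{p\in\cP}\ \sum_{e'\in\cE(x)}\mu_{T_1(p)^2}(e')
&\ll\cX(x,CP^2)+P^2\cX(x,CP)+P^5\cN_0(x,1)\\
&\ll N^\epsilon\big(P^4W(x)+P^7\eta(x)\big),
\end{align*}
since $P^2=N^{1/2}$. By Lemma \ref{lemma.mass} these terms contribute
$\ll N^\epsilon(P^4S+P^7)$.

For $p\ne p'$, the last two entries of \eqref{table} are too large. We
reduce them by transferring some Hecke operators to $\Phi$. For square-free
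$d$ prime to $N$, put
\[T_1(d)=\prod_{p\mid d}T_1(p)=\{\gamma\in M_2(R):\gamma^*\gamma=d\}.\]
Let $\ell_p(\gamma)$ be $1$ if $\gamma^{-1}e\gamma$ is $p$-integral and $0$
otherwise, and let $r_p(\gamma)=\ell_p(\gamma^{-1})$. Define
\[\tau_d=\1_{T_1(d)}\prod_{p\mid d}(1-\ell_p-r_p).\]
This function is $\Delta$-bi-invariant, invariant under inversion, and at
most $1$ in absolute value.

Let $\gamma\in T_1(d)$ and $p\mid d$. Then $\ell_p(\gamma)=1$ exactly when
$\gamma\Z_p^4$ is stable under $e$. This means that
$\gamma=\gamma_0\gamma'$, with $\gamma'\in T_1(d/p)$ and with
$\gamma_0\in T_1(p)\cap H$ unique modulo $\Delta$. Passing from $\gamma$ to
$\gamma'$ affects neither the condition $\gamma\notin H$ nor the functions
$\ell_{p'},r_{p'}$ for $p'\ne p$. The sum over $\gamma_0$ is the product of
the two $p$-th Hecke operators in the variable $x$, which multiplies
$\tilde f\otimes\tilde g$ by $p\lambda_f(p)\lambda_g(p)$. The same holds
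for $r_p$ and the variable $y$. Expanding
$1=\prod_{p\mid d}\big((1-\ell_p-r_p)+\ell_p+r_p\big)$, we find
\begin{equation}\label{sieve}
I(T_1(d);\Phi,\Phi)=\sum_{d_0d_1d_2=d}d_1d_2\,
I(\tau_{d_0};\Phi_{d_1},\Phi_{d_2}),
\end{equation}
where $\Phi_n$ has the coefficients $\lambda_f(n)\lambda_g(n)c(f,g)$.

Suppose that $d$ is a product of $j\le2$ distinct primes of $\cP$. Write
$de'$ as in \eqref{idempotent}, and let $q$ be the largest divisor of $d^2$
that divides $\xi$. We claim that
\begin{equation}\label{sievedmult}
\mu_{\tau_d}(e')\ll q.
\end{equation}
Let $p\mid d$. If $p\nmid\xi$, then $\Z_p^4$ has level $1$, and Lemma
\ref{lemma.local} leaves $O(1)$ lattices at $p$. If $p\mid\xi$, then $p$
divides $ab$ and $a+b$, so $e'$ is $p$-integral and $r_p(\gamma)=1$. In
this case $\tau_d(\gamma)\ne0$ forces $\ell_p(\gamma)=1$, so the Lagrangian
plane is stable under both $e$ and $e'$. It is thus a sum of lines
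$C_1\oplus C_2$ with $(\xi/p)C_2\subset C_1$. There are at most $2(p+1)$
such pairs if $p^2\nmid\xi$, and $(p+1)^2$ otherwise. This proves
\eqref{sievedmult}.

Summing over all $d$ with exactly $j$ prime factors, we deduce that
\begin{equation}\label{sievedsum}
\sum_d\ \sum_{e'\in\cE(x)}\mu_{\tau_d}(e')\ll N^\epsilon P^{2j}W(x).
\end{equation}
Indeed, there are three cases, each covered by Lemma \ref{lemma.count}.
\begin{itemize}
\item The terms with $q=1$ contribute $\ll\cX(x,CP^j)$.
\item Suppose $q\ge P^j$. The pair $(d,\xi)$ determines $(a,b)$ up to
order. So each of the $O(P^j)$ pairs $(d,q)$ contributes
$\ll q\,\cN(x,CP^j/q)\ll P^jW(x)$.
\item Otherwise $j=2$ and $q\in\cP$. Then $(a,b,\xi)/q$ is counted by
$\cX(x,CP)$, and these terms contribute $\ll P^2\cX(x,CP)$.
\end{itemize}

Finally we sum the absolute values of the terms of \eqref{sieve} over
$d=pp'$. If $d_0$ has $j$ prime factors, there are $O(P^{2-j})$ pairs
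$(d_1,d_2)$, and $d_1d_2\ll P^{2-j}$. For each pair we sum over $d_0$ using
\eqref{schur}, \eqref{sievedsum} and Lemma \ref{lemma.mass}. The total is
$\ll N^\epsilon P^4(S+N^{1/2})$. Together with \eqref{trivialorbit}, this
proves (1).
\end{proof}

\section{Applications}\label{sec.applications}

\subsection{The second moment}

\begin{proof}[Proof of Theorem \ref{mainthm}(ii)]
Take $\cG_\nu=\cF_\nu$ and $P=N^{1/4}$. Let $T=\sum_{p\in\cP}\pm T_1(p)$,
with the signs of the $\lambda_h(p)$. Its eigenvalue on $Y$ is at least
$2P^{3/2}A(h)$. Theorems \ref{thm.spectral} and \ref{thm.geometric} give
\[P^3A(h)^2S^2\ll N^{1+\epsilon}(P^4S+P^7).\]
If $S\ge P^3$, this yields $A(h)^2S\ll N^{5/4+\epsilon}$. If $S<P^3$, the
same bound holds because $A(h)\ll P$. By \eqref{Smoment} this is the first
assertion.

It remains to show that $A(h)\ge\#\cP/4$ with $O(N^\epsilon)$ exceptions.
As $N$ is square-free, the lifts $\Ad h$ are cuspidal and distinct. The
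large sieve of Duke and Kowalski \cite[Theorem 4]{DK} gives a constant
$C_0$ such that, for $X\ge N^{C_0}$ and $a_n$ supported on square-free
integers prime to $N$,
\[\sum_{h\in\cF_3}\Big|\sum_{n\le X}a_n\lambda_h(n^2)\Big|^2
\ll X^{1+\epsilon}\sum|a_n|^2.\]
Fix an integer $j\ge4C_0$, put $X=(2P)^j$, and let $a_n$ be the
characteristic function of the products of $j$ distinct primes of $\cP$.
Suppose that $A(h)<\#\cP/4$. Since
$\lambda_h(p^2)=\lambda_h(p)^2-1\le2|\lambda_h(p)|-1$, we have
$\sum_{p\in\cP}\lambda_h(p^2)<-\#\cP/2$. In the $j$-th power of this sum,
the terms with a repeated prime contribute $O((\#\cP)^{j-1})$. Hence
$|\sum a_n\lambda_h(n^2)|\gg(\#\cP)^j$. So the number of such $h$ is
$\ll X^{1+\epsilon}(\#\cP)^{-j}\ll N^\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(iii)]
Take $P=N^{1/6}$ and $T=\sum_{p\in\cP}T_2(p)$. For every $h$, its
eigenvalue on $Y$ is $\gg P^3/\log P$. Theorems \ref{thm.spectral} and
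\ref{thm.geometric} give, for $1\le Z\le N^{1/6}$,
\begin{equation}\label{final}
S^2\ll N^{1+\epsilon}\big(S/Z+N^{1/2}+B_Z\big).
\end{equation}
First let $\cG_\nu=\cF_\nu$. The sup-norm bound
$\|\tilde f\|_\infty\ll N^{1/4+\epsilon}$ of \cite{KNS} and Lemma
\ref{lemma.gl2} give $B_Z\ll N^{1/2+\epsilon}Z^2$. With $Z=N^{1/8}$ we
obtain $S\ll N^{7/8+\epsilon}$.

Next let $Z=N^{1/6}$, and let $\cG_\nu$ consist of the $f\in\cF_\nu$ with
$\int|\tilde f|^2\chi_Z\le N^{2/3}$. By Lemma \ref{lemma.gl2}, the sum of
these integrals over all of $\cF_\nu$ is $\ll N^{4/3+\epsilon}$. So
$\cG_\nu$ omits $O(N^{2/3+\epsilon})$ forms. Now \eqref{final} gives
$S\ll N^{5/6+\epsilon}$. Both assertions follow from \eqref{Smoment}.
\end{proof}

\subsection{Nonvanishing}\label{sec.nonvanishing}

\begin{proof}[Proof of Corollary \ref{maincor}]
Take $\cG_1,\cG_2$ as in Theorem \ref{mainthm}(iii). By \eqref{rows} and
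the Cauchy--Schwarz inequality, the pairs outside $\cG_1\times\cG_2$
contribute $\ll N^{-1/6+\epsilon}$ to \eqref{firstmoment}. Hence
$\sum_{\cG_1\times\cG_2}c(f,g)\gg1$. By Proposition \ref{prop.ichino}, the
Cauchy--Schwarz inequality and \eqref{Smoment}, the number of pairs with
nonzero central value is at least
\[\Big(\sum_{\cG_1\times\cG_2}c(f,g)\Big)^2\Big/
\sum_{\cG_1\times\cG_2}c(f,g)^2
\gg\frac{N^{2-\epsilon}}S\gg N^{7/6-\epsilon}.\]
If $h$ is not one of the exceptions in Theorem \ref{mainthm}(ii), we use
$\cG_\nu=\cF_\nu$ and $S\ll N^{3/4+\epsilon}$ instead, and get
$N^{5/4-\epsilon}$. The statement on triples follows because
$\#\cF_3\gg N^{1-\epsilon}$.
\end{proof}

\end{document}
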